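\documentclass[a4paper,reqno]{amsart}

\usepackage[main=british]{babel}
\usepackage[T1]{fontenc}
\usepackage{microtype,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem*{mainresult}{Main result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\II}{\mathrm{II}}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
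\DeclareMathOperator{\vol}{vol}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\paren}{\lparen}{\rparen}
\DeclarePairedDelimiter{\inp}{\langle}{\rangle}

\begin{document}

\title[SKT metrics on special affine manifolds]{Classification of
compact special affine manifolds with SKT metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A metric on an affine manifold induces a Hermitian metric on the
  tangent bundle.
  Cheng and Yau showed that if this is K\"ahler, and the manifold is
  compact with parallel volume, then the affine structure is
  Euclidean.
  We determine all compact affine manifolds with parallel volume for
  which the induced metric can be chosen to be SKT.
  They are the finite quotients of an explicit class of complete
  two-step affine nilmanifolds.
  In particular, the conjectures of Markus and of Auslander hold in
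  every dimension in the presence of an SKT metric.
  We deduce affine versions of the Streets--Tian and Fino--Vezzoni
  conjectures, with no integrality assumption on the holonomy.
  The main tool is the mean curvature flow of spacelike graphs in
  split signature.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Affine manifolds, that is manifolds with a flat torsion-free
connection, have long served as real models for complex geometry.
The tangent bundle of an affine manifold~\( M \) is a complex
manifold, and each Riemannian metric \( g \) on \( M \) induces a
Hermitian metric on~\( TM \).
The latter is K\"ahler exactly when \( g \) is \emph{Hessian},
see~\cite{Do,Sh}.
Any other condition from Hermitian geometry may be transferred to
\( M \) in the same way.
Our concern is with metrics that are \emph{strong K\"ahler with
torsion (SKT)}, also called pluriclosed, and with their relation to
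\emph{balanced} and \emph{Hermitian-symplectic} metrics.

An affine manifold is \emph{special} if it has a parallel volume
density.
The expected structure of the compact ones is described by two
classical conjectures.

\begin{conjecture}[Markus, Auslander; see \cite{FGH,Au}]
  \label{conj:MA}
  Let \( M \) be a compact affine manifold.
  \begin{enumerate}
  \item[\textup{(i)}] \( M \) is special if and only if it is
    complete.
  \item[\textup{(ii)}] If \( M \) is complete, then \( \pi_1(M) \) is
    virtually polycyclic.
  \end{enumerate}
\end{conjecture}

Part~(i) is known for nilpotent holonomy~\cite{FGH}, part~(ii) in
dimensions at most six~\cite{AMS}, and both parts for flat Lorentzian
manifolds~\cite{Ca,GK}.
Among results that assume the existence of a metric which need not be
parallel, the closest to ours concern the Hessian case.
Shima proved that a compact Hessian manifold is covered by a convex
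domain~\cite{Sh}, and Cheng and Yau proved that a compact special
Hessian manifold is \emph{Euclidean}, meaning that it has a parallel
Riemannian metric~\cite{CY}.
The second statement fails for SKT metrics, already on the two-torus.

On the complex side, Streets and Tian~\cite{ST} asked whether a
compact complex manifold with a Hermitian-symplectic metric must be
K\"ahler.
Fino and Vezzoni \cite{FiV1,FiV2} conjectured the same conclusion when
there is both an SKT metric and a balanced metric.
These statements were established for invariant complex structures on
nilmanifolds~\cite{EFV,FiV2,AN} and on further homogeneous quotients,
see for example~\cite{FrSw,Kw,CC}.
Both have very recently been proved for all compact complex
manifolds; we refer to Chen and Zheng~\cite{CZ} and also
to~\cite{P1,P2}.

If the linear holonomy of \( M \) preserves a lattice~\( \Lambda \),
then these theorems apply to the compact complex manifold
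\( TM/\Lambda \).
A general special affine manifold has no such lattice.
Moreover, even when there is one, the theorems do not say which
\( M \) carry SKT metrics.
This leaves the following problem.

\begin{question}
  \label{quest:M}
  Which compact special affine manifolds admit an SKT metric, and do
  they satisfy Conjecture~\ref{conj:MA}?
  Does the theorem of Cheng and Yau remain true if the Hessian metric
  is replaced by a Hermitian-symplectic metric, or by an SKT metric
  together with a balanced metric?
\end{question}

We have not seen the question in print in this form.
In this paper we answer it completely, in
Theorems~\ref{th:classification} and~\ref{th:compatibility}.

\begin{mainresult}
  Let \( M \) be a compact affine manifold that is special or
  complete.
  Then \( M \) admits an SKT metric if and only if it is finitely
  covered by one of the complete two-step affine nilmanifolds of
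  Definition~\ref{def:model}.
  In particular, Conjecture~\ref{conj:MA} holds for all compact affine
  manifolds with an SKT metric.

  If \( M \) admits a Hermitian-symplectic metric, or admits both an
  SKT metric and a balanced metric, then \( M \) is Euclidean.
\end{mainresult}

No homogeneity is assumed, and there is no hypothesis on the
fundamental group.
One consequence for compact complex manifolds is that \( TM/\Lambda \)
can only be SKT when it is finitely covered by a nilmanifold, see
Corollary~\ref{co:torusbundles}.
Example~\ref{ex:nonspecial} shows that the classification and the
statement about balanced metrics both fail if \( M \) is neither
special nor complete.
We do not decide whether a Hermitian-symplectic metric forces such an
\( M \) to be Hessian, and we prove nothing about
Conjecture~\ref{conj:MA} in the absence of an SKT metric.

Our starting point is that the SKT equation for \( g \) is the
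compatibility condition of Saint-Venant from linear elasticity.
It says that \( g \) is the metric induced on a spacelike graph
in~\( \bR^{n,n} \), which is invariant under an isometric action of
\( \pi_1(M) \).
For Hessian metrics the graph may be taken to be Lagrangian, a
description used by Hitchin~\cite{Hi}.
We move the graph by the spacelike mean curvature flow, as studied
in~\cite{Xi,LL}.
The curvature then decays like \( 1/t \).
Using completeness of the affine structure, we show that the diameter
of \( M \) is \( o(\sqrt{t}) \).
Hence \( M \) is almost flat, and the problem reduces to one about
nilpotent Lie algebras.

The paper is arranged as follows.
In~\S\ref{sec:prelims} we express the Hermitian conditions in affine
coordinates, construct the spacelike graph and describe the model
spaces.
Convexity and completeness are proved in~\S\ref{sec:complete}.
The flow is studied in~\S\ref{sec:flow}.
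Finally, \S\ref{sec:classification} contains the classification, its
consequences and the example mentioned above.

\section{Preliminaries}
\label{sec:prelims}

\subsection{Hermitian geometry of affine manifolds}
\label{subsec:affine}

Throughout, \( (M,\nabla) \) is a connected affine manifold of
dimension~\( n \) without boundary, \( \tM \) is its universal cover
and \( \Gamma = \pi_1(M) \).
We put \( V = \bR^n \) and write \( x\colon \tM \to V \) for a
developing map.
This is a local diffeomorphism with
\( x\circ\gamma = A_\gamma x + a_\gamma \) for \( \gamma \in \Gamma \).
One calls \( M \) \emph{convex} if \( x \) is a diffeomorphism onto a
convex open set, and \emph{complete} if it is a diffeomorphism
onto~\( V \).

The manifold is special when \( \abs{\det A_\gamma} = 1 \) for
all~\( \gamma \).
In that case we use only the charts given by~\( x \), and write
\( \mu \) for the measure on \( M \) that is Lebesgue measure in each
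of them.

Affine coordinates \( x^i \) on \( M \), with the corresponding fibre
coordinates \( y^i \), give holomorphic coordinates
\( z^i = x^i + \sqrt{-1}\,y^i \) on~\( TM \).
A Riemannian metric \( g \) on \( M \) defines the Hermitian metric on
\( TM \) with fundamental two-form
\begin{equation*}
  \sigma = g_{ij}\, dx^i \wedge dy^j
  = \tfrac{\sqrt{-1}}{2}\, g_{ij}\, dz^i \wedge d\bar{z}^j.
\end{equation*}
Here and below repeated indices are summed.

\begin{definition}
  \label{def:metrics}
  The metric \( g \) is
  \begin{enumerate}
  \item[(i)] \emph{Hessian} if \( \sigma \) is closed,
  \item[(ii)] \emph{balanced} if \( \sigma^{n-1} \) is closed,
  \item[(iii)] \emph{SKT} if \( \partial\bar\partial\sigma = 0 \),
  \item[(iv)] \emph{Hermitian-symplectic} if there is a two-form
    \( b \) on \( M \) for which the form
    \( (g_{ij}+b_{ij})\, dx^i\wedge dy^j \) is closed.
  \end{enumerate}
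\end{definition}

The form in~(iv) has \( (1,1) \)-part \( \sigma \), so it is a
symplectic form taming the complex structure.
Thus Hessian metrics are Hermitian-symplectic, and
Hermitian-symplectic metrics are SKT.
In coordinates, \( g \) is SKT if and only if
\begin{equation}
  \label{eq:SV}
  R_{ikjl} \coloneqq \partial_k\partial_l g_{ij}
  + \partial_i\partial_j g_{kl}
  - \partial_i\partial_l g_{kj}
  - \partial_k\partial_j g_{il} = 0,
\end{equation}
and \( g \) is balanced if and only if
\begin{equation}
  \label{eq:balanced}
  \partial_i \paren[\big]{\det(g)\, g^{ij}} = 0.
\end{equation}
Condition~(iv) says that locally
\( g_{ij} + b_{ij} = \partial_i \eta_j \) for some functions
\( \eta_j \).

Equation~\eqref{eq:SV} is linear in \( g \).
So if a finite cover of \( M \) has an SKT metric, then summing over
the sheets gives one on~\( M \).
The same applies to parallel metrics.

We will use two forms of the fact that a Jacobian determinant is a
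divergence.

\begin{lemma}
  \label{le:jacobian}
  Let \( M \) be compact and special.
  \begin{enumerate}
  \item[\textup{(i)}] Each Lipschitz vector field \( Y \) on \( M \)
    has \( \int_M \det(\id + \nabla Y)\, d\mu = \mu(M) \).
  \item[\textup{(ii)}] Suppose \( P \) is a smooth two-tensor that is
    locally of the form \( P_{ij} = \partial_i\eta_j \).
    Then each smooth one-form \( \zeta \) on \( M \) has
    \( \int_M \det(P + \nabla\zeta)\, d\mu = \int_M \det(P)\, d\mu \).
  \end{enumerate}
\end{lemma}

\begin{proof}
  For~(ii), let \( C^{ij} \) be the cofactor matrix of
  \( P + s\nabla\zeta \).
  This is a tensor on~\( M \), because the changes of chart have
  determinant \( \pm1 \).
  Being locally the cofactor matrix of a Jacobian, it satisfies
  \( \partial_i C^{ij} = 0 \).
  Hence
  \begin{equation*}
    \frac{d}{ds} \det(P + s\nabla\zeta) = C^{ij}\partial_i\zeta_j
    = \partial_i (C^{ij}\zeta_j),
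  \end{equation*}
  which integrates to zero.
  The same computation for \( \id + s\nabla Y \) gives~(i) when
  \( Y \) is smooth.
  The Lipschitz case follows by approximation in \( W^{1,n} \).
\end{proof}

\subsection{Potentials and spacelike graphs}
\label{subsec:graphs}

For a one-form \( \eta = \eta_j\, dx^j \) we write
\begin{equation*}
  (\delta\eta)_{ij} \coloneqq \tfrac12
  (\partial_i\eta_j + \partial_j\eta_i)
\end{equation*}
for the symmetric part of \( \nabla\eta \).
If \( g = \delta\eta \), then
\begin{equation}
  \label{eq:second}
  \partial_i\partial_j\eta_k
  = \partial_i g_{jk} + \partial_j g_{ik} - \partial_k g_{ij}.
\end{equation}
We regard one-forms on \( \tM \) as maps \( \tM \to V^* \).
Give \( E \coloneqq V \oplus V^* \) the quadratic form
\( q(v,\xi) = \inp{\xi,v} \), which has signature \( (n,n) \).

\begin{lemma}
  \label{le:potential}
  A metric \( g \) on \( M \) is SKT if and only if its lift to
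  \( \tM \) equals \( \delta\eta \) for some one-form~\( \eta \).
  In that case
  \begin{equation*}
    F \coloneqq (x,\eta)\colon \tM \to E
  \end{equation*}
  is a spacelike immersion with induced metric~\( g \).
  Moreover, \( F\circ\gamma = \rho(\gamma)\circ F \) for a
  homomorphism \( \rho \) from \( \Gamma \) to the affine isometries
  of \( (E,q) \).
  Adding the lift of a one-form on \( M \) to \( \eta \) does not
  change~\( \rho \).
\end{lemma}

\begin{proof}
  Substitution shows that each \( \delta\eta \)
  satisfies~\eqref{eq:SV}.
  Conversely, \eqref{eq:SV} says that the one-forms
  \( (\partial_i g_{kj} - \partial_k g_{ij})\, dx^j \) are closed.
  On \( \tM \) they are therefore equal to \( db_{ik} \) for functions
  \( b_{ik} = -b_{ki} \).
  Now
  \begin{equation*}
    \partial_k (g_{ij} + b_{ij})
    = \partial_k g_{ij} + \partial_i g_{jk} - \partial_j g_{ik}
  \end{equation*}
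  is symmetric in \( i \) and \( k \).
  So \( g_{ij} + b_{ij} = \partial_i\eta_j \) for functions
  \( \eta_j \) on~\( \tM \), and \( g = \delta\eta = F^*q \).

  For \( \gamma \in \Gamma \), the one-form \( \gamma^*\eta - \eta \)
  lies in the kernel of~\( \delta \).
  By~\eqref{eq:second} it is \( K_\gamma x + c_\gamma \), with
  \( c_\gamma \in V^* \) and \( K_\gamma\colon V \to V^* \)
  skew-symmetric.
  Thus \( F\circ\gamma = \rho(\gamma)\circ F \), where
  \begin{equation*}
    \rho(\gamma)(v,\xi) = \paren[\big]{A_\gamma v + a_\gamma,\
    (A_\gamma^{T})^{-1}(\xi + K_\gamma v + c_\gamma)}.
  \end{equation*}
  The maps of this shape form a group of affine isometries of
  \( (E,q) \), and each is determined by its restriction to
  \( F(\tM) \).
  Hence \( \rho \) is a homomorphism.
  The last statement is clear from the construction.
\end{proof}

The form \( q \) is negative definite on the normal bundle of~\( F \).
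We write \( \norm{\,\cdot\,} \) for the norms defined by \( g \) on
tangent vectors and by \( -q \) on normal vectors.
Let \( \II \) be the second fundamental form of \( F \), let
\( H = \tr_g \II \), and let \( D \) be the Levi-Civita connection
of~\( g \).

\begin{lemma}
  \label{le:II}
  We have \( \norm{\II} = \norm{D - \nabla} \).
  The sectional curvatures of \( g \) are bounded in absolute value by
  \( \norm{\II}^2 \).
\end{lemma}

\begin{proof}
  For \( \xi \in V^* \), the inner product of \( (0,\xi) \) with
  \( \partial_k F \) is \( \xi_k/2 \).
  So the tangential part of \( (0,\xi) \) has norm
  \( \norm{\xi}/2 \).
  As \( (0,\xi) \) is null, its normal part has the same norm.
  Now \( \II(\partial_i,\partial_j) \) is the normal part of
  \( (0,\partial_i\partial_j\eta) \), and \eqref{eq:second} gives
  \( \partial_i\partial_j\eta = 2g(D_{\partial_i}\partial_j,\,\cdot\,)
  \).
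  This proves the first claim.
  The second follows from the Gauss equation.
\end{proof}

\subsection{The model spaces}
\label{subsec:models}

Suppose \( V \) carries a bilinear product \( (X,Y) \mapsto XY \) with
\begin{equation}
  \label{eq:triple}
  X(YZ) = 0 = (XY)Z \qquad\text{for all \( X,Y,Z \in V \).}
\end{equation}
Then the affine maps
\begin{equation}
  \label{eq:N}
  v \mapsto v + av + a, \qquad a \in V,
\end{equation}
form a group \( N \), with composition law \( a + a' + aa' \).
This group is nilpotent of step at most two, preserves volume and acts
simply transitively on~\( V \).
Each inner product \( \inp{\,\cdot\,,\,\cdot\,} \) on \( V \) extends
to the \( N \)-invariant metric
\begin{equation}
  \label{eq:invariantmetric}
  g_v(X,Y) = \inp{X - vX,\, Y - vY}.
\end{equation}

\begin{lemma}
  \label{le:modelSKT}
  The metric~\eqref{eq:invariantmetric} is SKT if and only if
  \begin{equation}
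    \label{eq:modelSKT}
    \inp{XX,YY} = \abs{XY}^2 + \abs{YX}^2 - \inp{XY,YX}
    \qquad\text{for all \( X,Y \in V \).}
  \end{equation}
\end{lemma}

\begin{proof}
  The tensor \( R \) of~\eqref{eq:SV} has the algebraic symmetries of
  a Riemannian curvature tensor.
  It thus vanishes if and only if all \( R(X,Y,X,Y) \) do.
  We have
  \( \partial_Z\partial_W\, g(X,Y) = \inp{ZX,WY} + \inp{WX,ZY} \), so
  \begin{equation*}
    R(X,Y,X,Y) = 2\abs{YX}^2 + 2\abs{XY}^2 - 2\inp{XX,YY}
    - 2\inp{YX,XY}.
    \qedhere
  \end{equation*}
\end{proof}

\begin{definition}
  \label{def:model}
  An \emph{SKT model} is an affine manifold \( \Gamma'\backslash V \),
  where \( V \) has a product and an inner product satisfying
  \eqref{eq:triple} and~\eqref{eq:modelSKT}, and \( \Gamma' \) is a
  cocompact discrete subgroup of the group \( N \) of~\eqref{eq:N}.
\end{definition}

\begin{example}
  \label{ex:models}
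  We list the non-zero products of vectors of an orthonormal basis.
  \begin{enumerate}
  \item[(a)] The zero product gives the Euclidean tori.
  \item[(b)] For \( n = 2 \), take \( e_1e_1 = e_2 \).
    The models are tori whose linear holonomy contains non-trivial
    unipotent elements, so they are not Euclidean.
    For a suitable lattice~\( \Lambda \), the manifold
    \( TM/\Lambda \) is a Kodaira surface.
  \item[(c)] For \( n = 4 \), take
    \( e_1e_1 = e_2e_2 = \sqrt3\, e_3 \) and
    \( e_1e_2 = -e_2e_1 = e_4 \).
    Here \( N \) is the product of \( \bR \) with the Heisenberg
    group.
  \end{enumerate}
\end{example}

\section{Convexity and completeness}
\label{sec:complete}

From now until the end of~\S\ref{sec:flow}, we identify \( V^* \) with
\( V \) using the standard inner product, whose norm we denote by
\( \abs{\,\cdot\,} \).

\subsection{Convexity}

The following extends Shima's theorem from Hessian to SKT metrics.
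The second half of the proof is a version of Minty's result on the
domain of a maximal monotone operator~\cite{Mi}.

\begin{proposition}
  \label{pro:convex}
  A compact affine manifold with an SKT metric is convex.
\end{proposition}

\begin{proof}
  Let \( \eta \) be as in Lemma~\ref{le:potential}.
  For \( \varepsilon > 0 \) we have
  \begin{equation}
    \label{eq:minty}
    \abs{dx + \varepsilon\, d\eta}^2
    = \abs{dx - \varepsilon\, d\eta}^2 + 4\varepsilon g.
  \end{equation}
  As \( g \) is complete on \( \tM \), the map
  \( x + \varepsilon\eta\colon \tM \to V \) is a local diffeomorphism
  that pulls the standard metric back to a complete metric.
  It is therefore a covering map, and so a diffeomorphism.

  Taking \( \varepsilon = 1 \), we may write
  \( x - \eta = f(x + \eta) \) for a smooth map \( f\colon V \to V \).
  By~\eqref{eq:minty}, the derivative of \( f \) has operator norm
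  less than one at each point.
  So \( f \) strictly decreases distances, which says that
  \begin{equation}
    \label{eq:monotone}
    \inp{\eta(p) - \eta(p'),\, x(p) - x(p')} > 0
    \qquad\text{for \( p \ne p' \).}
  \end{equation}
  In particular, \( x \) is a diffeomorphism onto an open set
  \( \Omega \subseteq V \).

  Let \( v \) lie in the convex hull of \( \Omega \), which is open.
  Choose \( p_1,\dots,p_m \in \tM \) and \( r > 0 \) such that the
  convex hull of the points \( x(p_i) \) contains the closed ball of
  radius \( r \) about~\( v \).
  Let \( p_\varepsilon \) be the point at which
  \( x + \varepsilon\eta = v \), and put
  \( \eta_\varepsilon = \eta(p_\varepsilon) \).
  Applying~\eqref{eq:monotone} to \( p_\varepsilon \) and \( p_i \)
  gives
  \begin{equation*}
    \inp{\eta_\varepsilon,\, x(p_i) - v}
    + \varepsilon\abs{\eta_\varepsilon}^2
    \leqslant \inp{\eta(p_i),\, x(p_i) - v}
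    + \varepsilon\inp{\eta(p_i), \eta_\varepsilon}.
  \end{equation*}
  For some \( i \) the first term is at least
  \( r\abs{\eta_\varepsilon} \).
  Thus \( r\abs{\eta_\varepsilon} \leqslant
  C + C\varepsilon\abs{\eta_\varepsilon} \) with \( C \) independent
  of~\( \varepsilon \), and \( \eta_\varepsilon \) stays bounded as
  \( \varepsilon \to 0 \).
  It follows that \( x(p_\varepsilon) \to v \) and that
  \( (x+\eta)(p_\varepsilon) \) is bounded.
  Since \( x + \eta \) is a diffeomorphism onto~\( V \), a subsequence
  of the \( p_\varepsilon \) converges to some \( p \in \tM \).
  Then \( v = x(p) \in \Omega \).
\end{proof}

\subsection{Completeness}

Combining Proposition~\ref{pro:convex} with the next lemma, we see
that a compact special affine manifold with an SKT metric is complete.
The lemma was obtained for \( n \leqslant 5 \) by Jo and
Kim~\cite{JK}.
Our proof rests on Lemma~\ref{le:jacobian}(i), which is a form of the
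relation between volume and the radiance obstruction found by Goldman
and Hirsch~\cite{GH}.

\begin{lemma}
  \label{le:complete}
  A compact special affine manifold that is convex is complete.
\end{lemma}

\begin{proof}
  Write \( M = \Gamma\backslash\Omega \) and suppose that
  \( \Omega \ne V \).
  Let \( K \) be the recession cone of~\( \Omega \).
  It consists of the vectors \( w \) for which the ray
  \( v + \bR_{\geqslant0}\,w \) lies in \( \Omega \) for one, and
  hence every, \( v \in \Omega \).
  Put \( L = K \cap (-K) \).

  If \( K = L \), then \( \Omega/L \) is a bounded convex open set of
  positive dimension.
  The group \( \Gamma \) fixes its barycentre, and so preserves the
  Minkowski functional centred there.
  This gives a continuous function on \( M \) with image \( [0,1) \),
  which is impossible as \( M \) is compact.

  Thus \( K\setminus L \) is non-empty.
  It is convex and invariant under the linear holonomy.
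  Using a partition of unity, we obtain a smooth vector field \( Z \)
  on \( M \) whose lift to \( \Omega \) takes values in
  \( K\setminus L \).
  As \( -Z(v) \notin K \), there is a unique \( \tau(v) > 0 \) with
  \( v - \tau(v)Z(v) \in \partial\Omega \).
  The function \( \tau \) is \( \Gamma \)-invariant.

  We claim that \( \tau \) is locally Lipschitz.
  Indeed, \( 1/\tau(v) = \varphi_v(-Z(v)) \), where \( \varphi_v \) is
  the Minkowski functional of \( \Omega - v \).
  Suppose \( \Omega \) contains the closed balls of radius \( r \)
  about \( v \) and~\( v' \).
  Then \( \varphi_v \) is \( (1/r) \)-Lipschitz.
  Furthermore, convexity gives
  \( \Omega - v' \subseteq (1 + \abs{v - v'}/r)(\Omega - v) \), so
  \( \varphi_v \leqslant (1 + \abs{v - v'}/r)\,\varphi_{v'} \), and
  the same holds with \( v \) and \( v' \) exchanged.
  The claim follows.

  Hence \( Y = -\tau Z \) is a Lipschitz vector field on~\( M \).
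  The map \( v \mapsto v + Y(v) \) sends \( \Omega \) into the null
  set \( \partial\Omega \).
  By the area formula, \( \det(\id + \nabla Y) = 0 \) almost
  everywhere.
  This contradicts Lemma~\ref{le:jacobian}(i).
\end{proof}

\section{The fundamental group}
\label{sec:flow}

The aim of this section is to prove

\begin{theorem}
  \label{th:nilpotent}
  Let \( M \) be a compact complete affine manifold with an SKT
  metric.
  Then \( \pi_1(M) \) has a nilpotent subgroup of finite index.
\end{theorem}

We write \( M = \Gamma\backslash V \), denote the given metric by
\( g_0 \), and fix \( \eta_0\colon V \to V \) with
\( g_0 = \delta\eta_0 \).
Let \( B_r \) be the closed ball of radius \( r \) about the origin
of~\( V \).
Fix \( r \) so large that \( B_{r/2} \) maps onto~\( M \).

\subsection{The flow}

We look for one-forms \( \zeta_t \) on \( M \), with
\( \zeta_0 = 0 \), such that \( g = g_t \coloneqq g_0 + \delta\zeta_t \)
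is positive definite and
\begin{equation}
  \label{eq:flowM}
  \partial_t \zeta_k
  = g^{ij} \paren{2\,\partial_i g_{jk} - \partial_k g_{ij}}.
\end{equation}
The right-hand side is a one-form on~\( M \).
By~\eqref{eq:second}, the map \( \eta = \eta_t \coloneqq \eta_0 +
\zeta_t \) on \( V \) then satisfies
\begin{equation}
  \label{eq:flow}
  \cL\eta = 0, \qquad\text{where }
  \cL \coloneqq \partial_t - g^{ij}\partial_i\partial_j.
\end{equation}
So \eqref{eq:flowM} is a strictly parabolic quasilinear system on the
compact manifold~\( M \).
It has a smooth solution on a maximal interval \( [0,T) \) with
\( T > 0 \).
The immersions \( F_t = (x,\eta_t) \) are all equivariant for the same
homomorphism~\( \rho \).

\begin{remark}
  Up to a constant rescaling of time, \eqref{eq:flowM} induces the
  pluriclosed flow of~\cite{ST} on \( TM \).
  For Hessian metrics it is the Hesse--Koszul flow, which Puechmorel
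  and T\^o used to reprove results of Cheng and Yau~\cite{PT}.
  We will not need either fact.
\end{remark}

\begin{lemma}
  \label{le:curvature}
  The volume of \( (M,g_t) \) is non-decreasing in~\( t \).
  The maximum of \( \norm{\II}^2 \) over \( M \) is non-increasing and
  is at most \( n/(2t) \).
\end{lemma}

\begin{proof}
  By~\eqref{eq:flow} we have
  \( \partial_t F = g^{ij}\partial_i\partial_j F \), whose normal part
  is~\( H \).
  The tangential part is a \( \Gamma \)-invariant vector field.
  So after composing with the lift of an isotopy of~\( M \), we may
  assume in this proof that \( \partial_t F = H \).

  We now use the standard local evolution equations for spacelike
  mean curvature flow with negative definite normal bundle,
  see~\cite{Xi,LL}.
  Let \( S_1,\dots,S_n \) be the shape operators for an orthonormal
  normal frame.
  Then \( \partial_t\, d\!\vol_g = \norm{H}^2\, d\!\vol_g \) and
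  \begin{equation*}
    (\partial_t - \Delta_g)\norm{\II}^2
    = -2\norm{D\,\II}^2
    - 2\sum_{\alpha,\beta} \paren[\big]{\tr(S_\alpha S_\beta)}^2
    - 2\sum_{\alpha,\beta} \norm{[S_\alpha,S_\beta]}^2.
  \end{equation*}
  These are the Euclidean formulae, with the signs of
  \( \norm{H}^2 \) and of the quartic terms reversed.
  Since \( \sum_\alpha \tr(S_\alpha^2) = \norm{\II}^2 \), the
  right-hand side is at most \( -(2/n)\norm{\II}^4 \).
  By Lemma~\ref{le:II}, \( \norm{\II}^2 \) is a function on the compact
  manifold~\( M \), so the maximum principle gives the result.
\end{proof}

\subsection{Growth of the potential}

The next estimate compares \( F_t \) with the quadrics in \( E \)
centred at points of the initial graph.
Quadrics of this type are the usual barriers for the spacelike flow,
cf.~\cite{LL}.

\begin{lemma}
  \label{le:barrier}
  For all \( v,w \in V \) and \( t \in [0,T) \), we have
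  \begin{equation*}
    \inp{\eta_t(v) - \eta_0(w),\, v - w} \geqslant -2nt.
  \end{equation*}
\end{lemma}

\begin{proof}
  Fix \( w \in V \) and \( T' < T \), and put
  \begin{equation*}
    f(v,t) = \inp{\eta_t(v) - \eta_0(w),\, v - w} + 2nt.
  \end{equation*}
  Then \( f(\,\cdot\,,0) \geqslant 0 \) by~\eqref{eq:monotone}, and
  \eqref{eq:flow} gives
  \( \cL f = -2g^{ij}\partial_i\eta_j + 2n = 0 \).

  To apply the maximum principle on the non-compact space \( V \), we
  need a proper supersolution that dominates~\( f \).
  Let \( \ell(\gamma) \) be the word length of \( \gamma \) for a
  finite symmetric generating set of~\( \Gamma \).
  As \( F_t\circ\gamma = \rho(\gamma)\circ F_t \), and \( f - 2nt \)
  is a quadratic function of \( F_t \), there are constants \( C \)
  and \( c > 1 \) with
  \begin{equation*}
    \abs{f} \leqslant C c^{\ell(\gamma)}
    \qquad\text{on \( \gamma B_r \times [0,T'] \).}
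  \end{equation*}
  Choose a smooth compactly supported function \( \chi \geqslant 0 \)
  on \( V \) with \( \chi \geqslant 1 \) on~\( B_r \), and set
  \begin{equation*}
    \psi = \sum_{\gamma\in\Gamma} (2c)^{\ell(\gamma)}\,
    \chi\circ\gamma^{-1}.
  \end{equation*}
  On \( \gamma B_r \) we have \( \psi \geqslant (2c)^{\ell(\gamma)} \).
  Since \( \Gamma \) acts properly, the only terms whose supports meet
  \( \gamma B_r \) are those indexed by \( \gamma\gamma' \), with
  \( \gamma' \) in a fixed finite set.
  The operator \( g^{ij}\partial_i\partial_j \) is
  \( \Gamma \)-invariant.
  It follows that
  \( \abs{g^{ij}\partial_i\partial_j\psi} \leqslant \kappa\psi \) on
  \( V\times[0,T'] \) for some constant~\( \kappa \).

  For \( \varepsilon > 0 \), put
  \( u = f + \varepsilon e^{(\kappa+1)t}\psi \).
  Then \( \cL u > 0 \).
  Moreover, \( u \) is positive at \( t = 0 \), and is positive
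  outside a compact subset of \( V\times[0,T'] \).
  At an earliest zero of \( u \) we would have \( \cL u \leqslant 0 \),
  so \( u > 0 \) everywhere.
  Now let \( \varepsilon \to 0 \).
\end{proof}

Because \( M \) is complete, the point \( w \) in
Lemma~\ref{le:barrier} may be taken arbitrarily far from \( v \) in
any direction.
Put \( m(t) \coloneqq \max_{B_r}\abs{\eta_t} \).

\begin{corollary}
  \label{co:growth}
  For all \( s > 0 \) and \( t \in [0,T) \), we have
  \begin{equation}
    \label{eq:growth}
    m(t) \leqslant \max_{B_{r+s}}\abs{\eta_0} + \frac{2nt}{s}.
  \end{equation}
  Each line segment in \( B_r \) has \( g_t \)-length at most
  \( 2\sqrt{r\,m(t)} \).
  In particular, \( \diam(M,g_t)^2 \leqslant 4r\,m(t) \).
\end{corollary}

\begin{proof}
  Take \( w = v + se \) in Lemma~\ref{le:barrier}, with
  \( \abs{e} = 1 \).
  This gives
  \begin{equation*}
    \inp{\eta_t(v),e} \leqslant \inp{\eta_0(v+se),e} + 2nt/s,
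  \end{equation*}
  and hence~\eqref{eq:growth}.
  By the Cauchy--Schwarz inequality, the squared length of the segment
  from \( v \) to \( v' \) in \( B_r \) is at most
  \begin{equation*}
    \int_0^1 (g_t)_{v + \lambda(v'-v)}(v'-v,\,v'-v)\, d\lambda
    = \inp{\eta_t(v') - \eta_t(v),\, v' - v} \leqslant 4r\,m(t).
    \qedhere
  \end{equation*}
\end{proof}

\subsection{Long-time behaviour}

\begin{proposition}
  \label{pro:longtime}
  The solution of~\eqref{eq:flowM} exists for all \( t \geqslant 0 \).
\end{proposition}

\begin{proof}
  Suppose \( T < \infty \).
  We write \( C \) for positive constants that are independent of
  \( t \in [0,T) \).
  By Lemma~\ref{le:curvature} and Corollary~\ref{co:growth}, the
  quantities \( \norm{\II} \) and \( m(t) \) are bounded, as are the
  \( g_t \)-lengths of segments in~\( B_r \).

  Let \( e \) be a constant vector field with \( \abs{e} = 1 \).
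  Then \( X(g(e,e)) = 2g((D-\nabla)_X e,e) \), so Lemma~\ref{le:II}
  gives \( \norm{d\log g(e,e)} \leqslant 2\norm{\II} \).
  Integrating along segments, we find
  \begin{equation}
    \label{eq:harnack}
    (g_t)_v \leqslant C\,(g_t)_{v'}
    \qquad\text{for all \( v,v' \in B_r \).}
  \end{equation}
  On the other hand,
  \begin{equation*}
    \int_{-r}^{r} (g_t)_{\lambda e}(e,e)\, d\lambda
    = \inp{\eta_t(re) - \eta_t(-re),\, e} \leqslant 2m(t).
  \end{equation*}
  With~\eqref{eq:harnack}, this bounds the eigenvalues of \( g_t \)
  from above on~\( B_r \).
  We also have
  \begin{equation*}
    \int_{B_r} \sqrt{\det g_t}\; dx \geqslant \vol(M,g_t)
    \geqslant \vol(M,g_0).
  \end{equation*}
  Using \eqref{eq:harnack} again, we get
  \( \det g_t \geqslant 1/C \) on~\( B_r \).
  Thus \( \cL \) is uniformly parabolic on \( B_r\times[0,T) \).

  By~\eqref{eq:second} and Lemma~\ref{le:II}, the second spatial
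  derivatives of \( \eta \) are now bounded on \( B_r\times[0,T) \).
  So is \( \eta \) itself, and by~\eqref{eq:flow} so is
  \( \partial_t\eta \).
  Interpolation shows that the first spatial derivatives of
  \( \eta \), and therefore the coefficients \( g^{ij} \), are
  uniformly H\"older continuous in space and time.
  Each component of \( \eta \) solves the scalar equation
  \( \cL\eta_k = 0 \).
  Repeated use of the interior Schauder estimates bounds all
  derivatives of \( \eta \) on \( B_{r/2}\times[T/2,T) \).
  Hence \( \zeta_t \) converges smoothly on \( M \) as \( t \to T \),
  and the limit of \( g_t \) is positive definite.
  The solution thus extends beyond~\( T \), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nilpotent}]
  By Proposition~\ref{pro:longtime} and~\eqref{eq:growth}, we have
  \( \limsup_{t\to\infty} m(t)/t \leqslant 2n/s \) for every
  \( s > 0 \).
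  So \( m(t)/t \to 0 \).
  Lemmas~\ref{le:II} and~\ref{le:curvature}, with
  Corollary~\ref{co:growth}, now give
  \begin{equation*}
    \max_M \abs{\sec(g_t)} \cdot \diam(M,g_t)^2
    \leqslant \frac{n}{2t}\cdot 4r\,m(t) \longrightarrow 0.
  \end{equation*}
  Gromov's theorem on almost flat manifolds~\cite{Gr,BK} says that a
  compact Riemannian \( n \)-manifold is finitely covered by a
  nilmanifold whenever the left-hand side is below a positive constant
  depending only on~\( n \).
\end{proof}

\section{Classification and compatibility}
\label{sec:classification}

\subsection{The classification}

We recall two known results.
The first is part of \cite[Theorem~A]{FGH}.

\begin{proposition}
  \label{pro:FGH}
  Let \( \Gamma'\backslash V \) be a compact complete affine manifold
  with \( \Gamma' \) nilpotent.
  Then \( \Gamma' \) is a lattice in a connected group \( N \) of
  affine transformations that have unipotent linear parts, and \( N \)
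  acts simply transitively on~\( V \). \qed
\end{proposition}

In the second, the statement about the centre is
from~\cite[\S3]{EFV} and that about the step is from~\cite{AN}.

\begin{proposition}
  \label{pro:AN}
  Let \( \mathfrak{g} \) be a real nilpotent Lie algebra with a
  complex structure \( J \) and a compatible SKT metric.
  Then the centre of \( \mathfrak{g} \) is \( J \)-invariant, and
  \( \mathfrak{g} \) has step at most two. \qed
\end{proposition}

\begin{theorem}
  \label{th:classification}
  For a compact affine manifold \( M \), the following are equivalent.
  \begin{enumerate}
  \item[\textup{(i)}] \( M \) is special and admits an SKT metric.
  \item[\textup{(ii)}] \( M \) is complete and admits an SKT metric.
  \item[\textup{(iii)}] Some finite cover of \( M \) is affinely
    isomorphic to an SKT model.
  \end{enumerate}
\end{theorem}

\begin{proof}
  An SKT model is special and has an SKT metric by
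  Lemma~\ref{le:modelSKT}.
  Both properties descend along finite covers, so (iii) implies~(i).
  Proposition~\ref{pro:convex} and Lemma~\ref{le:complete} show that
  (i) implies~(ii).

  Assume~(ii).
  By Theorem~\ref{th:nilpotent}, there is a finite cover
  \( M' = \Gamma'\backslash V \) with \( \Gamma' \) nilpotent.
  Let \( N \) be as in Proposition~\ref{pro:FGH}, so
  \( M' \cong \Gamma'\backslash N \).

  We first average the metric, in the manner of~\cite{FiG}.
  Given a tensor field on~\( M' \), express it in an
  \( N \)-invariant frame \( E_1,\dots,E_n \) and replace each
  coefficient by its mean for the Haar measure.
  The vector fields \( \nabla_{E_i}E_j \) are \( N \)-invariant, and
  \( E_i f \) has mean zero for every function \( f \), since \( N \)
  is unimodular.
  Thus averaging commutes with~\( \nabla \).
  It preserves positive definiteness, and \eqref{eq:SV} is a linear
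  condition on \( \nabla^2 g \).
  We therefore obtain an \( N \)-invariant SKT metric \( g \)
  on~\( V \).

  For \( X \in V \), the Lie algebra of \( N \) has a unique element
  \( v \mapsto L_X v + X \) with translation part~\( X \).
  Define a product on \( V \) by \( XY \coloneqq L_X Y \).
  Together with the translations in the fibres, \( N \) generates a
  group \( G = N\ltimes V \) that acts simply transitively on
  \( TV = V\otimes\bC \).
  It consists of unipotent complex affine maps that
  preserve~\( \sigma \).
  So \( G \) is a nilpotent Lie group with a left-invariant SKT
  structure.
  Its Lie algebra is \( V\oplus JV \), with
  \begin{equation*}
    [X,Y] = XY - YX, \qquad [X,JY] = J(XY), \qquad [JX,JY] = 0
  \end{equation*}
  for \( X,Y \in V \).

  By Proposition~\ref{pro:AN}, the element \( J(YZ) = [Y,JZ] \) is
  central, and hence so is \( YZ \).
  Taking their brackets with \( X \) and \( JX \), respectively, gives
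  \( X(YZ) = 0 \) and \( (YZ)X = 0 \).
  Thus \eqref{eq:triple} holds.
  The exponential of \( v \mapsto L_Xv + X \) is then the
  map~\eqref{eq:N} with \( a = X + \frac12 XX \), so \( N \) is the
  group of~\S\ref{subsec:models}.
  The invariant metric \( g \) has the
  form~\eqref{eq:invariantmetric}, and Lemma~\ref{le:modelSKT}
  gives~\eqref{eq:modelSKT}.
\end{proof}

This has the following consequence for compact complex manifolds.

\begin{corollary}
  \label{co:torusbundles}
  Let \( M \) be a compact affine manifold and let
  \( \Lambda \subset TM \) be a parallel bundle of lattices of full
  rank.
  If the compact complex manifold \( TM/\Lambda \) admits any SKT
  metric, then it is finitely covered by a nilmanifold of step at most
  two with an invariant complex structure.
\end{corollary}

\begin{proof}
  Over a small open set of \( M \), translations by parallel vector
  fields give a holomorphic torus action on \( TM/\Lambda \).
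  Averaging over these tori produces an SKT metric whose Hermitian
  matrix \( (h_{ij}) \) in the coordinates \( z^i \) depends only
  on~\( x \).
  Then \( h \) satisfies~\eqref{eq:SV}, and so does its real part,
  which is a Riemannian metric on~\( M \).
  The existence of \( \Lambda \) implies that \( M \) is special.
  In the notation of the proof of Theorem~\ref{th:classification},
  \( TM/\Lambda \) is now finitely covered by
  \( (\Gamma'\ltimes\Lambda_0)\backslash G \), where \( \Lambda_0 \) is
  the fibre of \( \Lambda \) over the origin.
\end{proof}

\subsection{Hermitian-symplectic and balanced metrics}

The non-Euclidean models all carry the same type of obstruction.

\begin{lemma}
  \label{le:expansive}
  On an SKT model whose product is not zero, there is a one-form
  \( \zeta \) such that \( \delta\zeta \) is positive semi-definite
  and nowhere zero.
\end{lemma}

\begin{proof}
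  Let \( e_1,\dots,e_n \) be an orthonormal basis of \( V \), and put
  \( c = \sum_i e_ie_i \).
  The one-form \( \zeta_v(X) = -\inp{c,\, X - vX} \) is
  \( N \)-invariant, so it descends to the model.
  By~\eqref{eq:modelSKT}, we have
  \begin{equation*}
    \delta\zeta(X,X) = \inp{c,XX}
    = \sum_{i=1}^n \paren[\big]{\abs{e_iX}^2 + \abs{Xe_i}^2
    - \inp{e_iX,Xe_i}}
    \geqslant \frac12\sum_{i=1}^n \abs{e_iX}^2.
    \qedhere
  \end{equation*}
\end{proof}

\begin{theorem}
  \label{th:compatibility}
  Let \( M \) be a compact affine manifold that is special or
  complete.
  Then the following are equivalent.
  \begin{enumerate}
  \item[\textup{(i)}] \( M \) is Euclidean.
  \item[\textup{(ii)}] \( M \) admits a Hermitian-symplectic metric.
  \item[\textup{(iii)}] \( M \) admits an SKT metric and admits a
    balanced metric.
  \end{enumerate}
\end{theorem}

\begin{proof}
  A parallel metric satisfies all the conditions of
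  Definition~\ref{def:metrics}, so (i) implies (ii) and~(iii).

  If (ii) or (iii) holds, then \( M \) has an SKT metric.
  By Theorem~\ref{th:classification} we may pass to a finite cover and
  assume that \( M \) is an SKT model.
  It suffices to show that the product is zero.
  Suppose it is not, and take \( \zeta \) from
  Lemma~\ref{le:expansive}.

  In case~(ii), let \( g \) and \( b \) be as in
  Definition~\ref{def:metrics}(iv), and put \( P = g + b \).
  Adding a skew-symmetric matrix to a positive definite symmetric one
  does not decrease the determinant.
  So for \( s > 0 \) we have
  \begin{equation*}
    \det(P + s\nabla\zeta) \geqslant \det(g + s\,\delta\zeta)
    \geqslant \det(g)\paren[\big]{1 + s\tr_g \delta\zeta}.
  \end{equation*}
  The integral of the right-hand side tends to infinity with~\( s \),
  contradicting Lemma~\ref{le:jacobian}(ii).

  In case~(iii), let \( g \) be the balanced metric.
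  By~\eqref{eq:balanced}, we have
  \begin{equation*}
    0 = \int_M \partial_i\paren[\big]{\det(g)\, g^{ij}\zeta_j}\, d\mu
    = \int_M \det(g) \tr_g \delta\zeta\; d\mu > 0,
  \end{equation*}
  which is again a contradiction.
\end{proof}

Finally, we show that the hypothesis of being special or complete
cannot be dropped.
Freibert and Swann~\cite[\S4.2]{FrSw} found a complex structure on the
non-unimodular Lie algebra
\( \mathfrak{aff}_{\bR}\oplus\mathfrak{h}_3\oplus\bR \) that has SKT
and balanced metrics, but no K\"ahler metric.
Their example may be realised over a compact affine manifold, as
follows.

\begin{example}
  \label{ex:nonspecial}
  Let \( M_0 \) be a torus from Example~\ref{ex:models}(b), with
  affine coordinates \( (u,w) \), and let \( S \) be the quotient of
  the half-line \( s > 0 \) by \( s \mapsto 2s \).
  The compact affine manifold \( M = S\times M_0 \) is neither special
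  nor complete.
  It has the global frame
  \begin{equation*}
    E_1 = s\,\partial_s, \qquad E_2 = \partial_u + u\,\partial_w,
    \qquad E_3 = \partial_w.
  \end{equation*}
  The metric for which this frame is orthonormal is a product of SKT
  metrics, and so is SKT.

  Now consider the metric \( g \) with
  \begin{equation*}
    g^{-1} = 2E_1\otimes E_1 + E_2\otimes E_2 + E_3\otimes E_3
    + E_1\otimes E_3 + E_3\otimes E_1.
  \end{equation*}
  In the coordinates \( (s,u,w) \), we have \( \det(g) = s^{-2} \) and
  \begin{equation*}
    \det(g)\, g^{-1} =
    \begin{pmatrix}
      2 & 0 & s^{-1} \\
      0 & s^{-2} & us^{-2} \\
      s^{-1} & us^{-2} & (1+u^2)s^{-2}
    \end{pmatrix}.
  \end{equation*}
  Each row has zero divergence, so \( g \) is balanced.

  A Hessian metric on \( M \) would restrict to a Hessian metric on
  the totally geodesic torus \( \{1\}\times M_0 \).
  This torus is special and is not Euclidean, so
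  Theorem~\ref{th:compatibility} shows that \( M \) has no Hessian
  metric.
\end{example}

\end{document}
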